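\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\MA{Monge--Amp\`ere }
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title[$W^{2,1+\eps}$ estimates for Hessian equations]{Global $W^{2,1+\eps}$ estimates for Hessian equations with measurable right-hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $W^{2,1+\eps}$ estimates for the $k$-Hessian equation, $2\le k\le n$, when the right-hand side is only measurable and lies between two positive constants. They hold up to the boundary for the Dirichlet problem with smooth boundary data, in the interior under a Pogorelov-type condition, and for every local solution when $k=2$. The proof uses neither sections nor affine invariance.
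\end{abstract}

\maketitle

\section{Introduction}
Let $2\le k\le n$, let $\Omega\subset\R^n$ be a bounded domain, and let $f$ be a measurable function with
\begin{equation}\label{fBound}
1\le f\le\Lambda .
\end{equation}
This paper concerns the second derivatives of $k$-convex solutions to
\begin{equation}\label{Eq}
\sigma_k(D^2u)=f\quad\text{in }\Omega,
\end{equation}
where $\sigma_k(M)$ is the $k$-th elementary symmetric function of the eigenvalues of $M$. Solutions are continuous and are understood in the sense of Hessian measures \cite{TW}. Any positive lower bound for $f$ reduces to \eqref{fBound} by scaling. The Hessian of a $k$-convex function is a matrix-valued measure. The question is whether \eqref{fBound} forces this measure to be a function, and whether that function is better than integrable.

For $k=n$, the \MA equation, the answer is known. Caffarelli \cite{C} proved interior $W^{2,p}$ estimates for strictly convex solutions when $f$ is continuous, and Wang \cite{W1} showed that no fixed $p>1$ works for all $\Lambda$. Under \eqref{fBound} alone, De Philippis--Figalli \cite{DF} proved the $W^{2,1}$ estimate, which De Philippis--Figalli--Savin \cite{DFS} and Schmidt \cite{Sch} improved to $W^{2,1+\eps}$. Savin--Yu \cite{SY} carried it up to the boundary under the natural boundary condition of optimal transport; for the Dirichlet problem see \cite{Le}. More recently, Collins--Tong \cite{CT} obtained global $W^{2,p}$ estimates in the setting of \cite{SY} for Dini continuous densities, and the sharp planar exponent is studied in \cite{LYYZ}.

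The arguments of \cite{DF,DFS,Sch,SY} rest on affine invariance and on the geometry of sections. Neither is available when $k<n$, and the solutions need not even be convex. For smooth $f$ one has the classical theory of Caffarelli--Nirenberg--Spruck \cite{CNS} and the Pogorelov estimate of Chou--Wang \cite{CW}. For rough $f$ one has H\"older and potential estimates \cite{T,La}. For $k=2$, global $W^{2,p}$ estimates for all finite $p$, which require control on the oscillation of $f$, are the subject of Lyu's preprint \cite{Ly}. To the best of our knowledge, when $2\le k<n$ and $f$ satisfies only \eqref{fBound}, it was not known that $D^2u$ has no singular part.

We extend the $W^{2,1+\eps}$ theory to every $k$. A smooth bounded domain is called \emph{uniformly $(k-1)$-convex} if $\sigma_1,\dots,\sigma_{k-1}$ of the principal curvatures of its boundary are positive. In the three theorems below,
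\[
\eps=c(n)/\Lambda
\]
for a constant $c(n)>0$ that depends only on the dimension.

\begin{thm}\label{Global}
Let $\Omega$ be uniformly $(k-1)$-convex and let $\varphi\in C^\infty(\overline\Omega)$. Suppose $u\in C(\overline\Omega)$ solves \eqref{Eq}, with $f$ as in \eqref{fBound} and $u=\varphi$ on $\partial\Omega$. Then $u\in W^{2,1+\eps}(\Omega)$ and
\[
\int_\Omega|D^2u|^{1+\eps}\le C(n,\Lambda,\Omega,\varphi).
\]
\end{thm}

In the interior, smooth boundary data can be replaced by the condition that Chou--Wang use for smooth $f$.

\begin{thm}\label{Interior}
Let $\Omega$ be uniformly $(k-1)$-convex, for instance a ball, and let $u\in C(\overline\Omega)$ solve \eqref{Eq} with $f$ as in \eqref{fBound}. Suppose $v\in C(\overline\Omega)$ is $k$-convex and $v\le u$ on $\partial\Omega$. Then
\[
u\in W^{2,1+\eps}_{\rm loc}(\{v>u\}).
\]
If $f$ is also continuous, then $u\in W^{2,p}_{\rm loc}(\{v>u\})$ for every $p<\infty$.
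\end{thm}

When $k=n$ and $v$ is affine, $\{v>u\}$ is a section, and this recovers the interior regularity in \cite{C,DFS,Sch}. For $k=2$ no such condition is needed.

\begin{thm}\label{Quadratic}
Let $k=2$ and let $u$ be a bounded solution of \eqref{Eq} in $B_1\subset\R^n$, with $f$ as in \eqref{fBound}. Then $u\in W^{2,1+\eps}(B_{1/2})$ and
\[
\int_{B_{1/2}}|D^2u|^{1+\eps}\le C(n,\Lambda,\|u\|_{L^\infty(B_1)}).
\]
\end{thm}

The exponent in the last two theorems has to tend to $1$ as $\Lambda\to\infty$. Indeed, let $V$ be one of the planar examples of \cite{W1}, which are singular at $0$, vanish there, and are positive elsewhere. Then $u=V(x_1,x_2)+\frac12\sum_{3\le i\le k}x_i^2$ solves \eqref{Eq} with $f=\det D^2V$. Theorem \ref{Interior} applies in $B_1$ with $v=\delta(\frac12+A\sum_{i\le k}x_i^2-\sum_{i>k}x_i^2)$, for $A$ large and $\delta$ small. Also, Theorem \ref{Quadratic} fails for $k\ge3$, even when $f\equiv1$. This follows from Mooney's singular solutions \cite{M} in $\R^k$, viewed as functions on $\R^n$.

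We do not claim that $c(n)/\Lambda$ is the best rate. We also leave open whether every local solution is in $W^{2,1}_{\rm loc}$ when $3\le k<n$.

The main idea is a Calder\'on--Zygmund truncation that preserves $k$-convexity. Ignoring a weight, for each large $t$ we construct a $k$-convex function $W\ge u$ with $\Delta W\le Ct$, such that $E=\{W>u\}$ satisfies $t|E|\le C\int_{\{\Delta u>t\}}\Delta u$. The divergence structure of $\sigma_k$ and G\aa rding's theory then give
\[
\int_E\Delta W=\int_E\Delta u,\qquad \int_E\frac{\Delta W}{\Delta u}\le k\Lambda|E|.
\]
Together these yield a reverse weak-type inequality, which improves itself as in Gehring's lemma \cite{Ge}. To build $W$ we start from an envelope of paraboloids in the style of Lasry--Lions \cite{LL}, and project it onto $k$-convex functions by Berman's exponential penalization \cite{Be}. Its Hessian is controlled by the computation of Chou--Wang. In this way a maximum principle for smooth data is turned into an integral estimate for measurable data.

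Section 2 gathers the algebra and two pointwise estimates. Section 3 constructs the truncation, and Section 4 deduces a weighted estimate. Section 5 treats a boundary layer. The theorems are proved in Sections 6 and 7.

\section{Preliminaries}
\subsection{Admissible matrices}
Let $\Gamma_k$ be the set of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$, and put $\sigma_k^{ij}=\partial\sigma_k/\partial M_{ij}$. Repeated matrix indices are summed. We use the following standard facts \cite{Ga,CNS,W2}.

The set $\Gamma_k$ is an open convex cone, $\sigma_k$ vanishes on its boundary, and its closure contains the nonnegative matrices. On $\overline\Gamma_k$ the function $\sigma_k^{1/k}$ is concave, and $\sigma_k(M+N)\ge\sigma_k(M)$. If $M\in\Gamma_k$, then its restriction $M'$ to $e_n^\perp$ lies in $\Gamma_{k-1}$, and $\sigma_k^{nn}(M)=\sigma_{k-1}(M')$. Since $(\tr M)^2-|M|^2=2\sigma_2(M)$, we have
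\begin{equation}\label{Trace}
|M|\le\tr M\quad\text{on }\overline\Gamma_k.
\end{equation}
For every smooth $u$ one has Reilly's identity \cite{R}
\begin{equation}\label{Div}
\partial_i\big(\sigma_k^{ij}(D^2u)\big)=0.
\end{equation}
We write $F=\log\sigma_k$ and $F^{ij}=\sigma_k^{ij}/\sigma_k$.

\begin{lem}\label{Garding}
For $M\in\Gamma_k$ and $N\in\overline\Gamma_k$ there are numbers $0\le\mu_1\le\dots\le\mu_k$, depending continuously on $M$ and $N$, such that
\[
F^{ij}(M)N_{ij}=\sum\mu_i,\qquad \frac{\sigma_k(N)}{\sigma_k(M)}=\prod\mu_i,\qquad \tr N\le\mu_k\tr M.
\]
\end{lem}
\begin{proof}
By G\aa rding's theorem \cite{Ga}, $\sigma_k$ is hyperbolic with respect to every $M\in\Gamma_k$. That is, $\sigma_k(sM-N)=\sigma_k(M)\prod(s-\mu_i)$ with real $\mu_i$. No root is negative, because $N+sM\in\Gamma_k$ for $s>0$. Comparing coefficients gives the two identities. The matrix $sM-N$ lies in $\Gamma_k$ for large $s$, and it cannot reach $\partial\Gamma_k$ while $s>\mu_k$. So its trace is positive for $s>\mu_k$.
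\end{proof}

Taking $N=\xi\otimes\xi$ and then $N=I$, we obtain for $M\in\Gamma_k$
\begin{equation}\label{Lower}
(F^{ij}(M))\ge\frac{I}{\tr M},\qquad \sum_iF^{ii}(M)\ge\sigma_k(M)^{-1/k}.
\end{equation}

\subsection{Solutions and their approximation}
A $C^2$ function is \emph{admissible} if its Hessian lies in $\Gamma_k$. A continuous function is \emph{$k$-convex} if it is locally a uniform limit of admissible functions. Its mollifications then have Hessians in $\overline\Gamma_k$.

By \cite{TW}, $\sigma_k(D^2u)$ extends to $k$-convex functions as a measure that is weakly continuous under locally uniform convergence. The comparison principle also holds: if $u,v\in C(\overline\Omega)$ are $k$-convex, $\sigma_k(D^2u)\ge\sigma_k(D^2v)$ as measures, and $u\le v$ on $\partial\Omega$, then $u\le v$.

We need the classical existence theorem. It is due to \cite{CNS} when $\Phi=\Phi(x)$. Monotone dependence on the unknown does not affect the a priori estimates; see also \cite{Gu}.

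\begin{thm}\label{CNS}
Let $\Omega$ be uniformly $(k-1)$-convex and $\varphi\in C^\infty(\overline\Omega)$. Let $\Phi\in C^\infty(\overline\Omega\times\R)$ be positive and nondecreasing in its last variable. Then there is a unique $z\in C^\infty(\overline\Omega)$, admissible in $\overline\Omega$, with $\sigma_k(D^2z)=\Phi(x,z)$ in $\Omega$ and $z=\varphi$ on $\partial\Omega$.
\end{thm}

We denote by $\omega$ the solution with $\Phi=1$ and $\varphi=0$. It is negative in $\Omega$, and by Hopf's lemma $|\omega|$ is comparable to the distance to $\partial\Omega$.

The next gradient bound involves no derivative of $f$. It is proved by the two-point method of Ishii--Lions \cite{IL}.

\begin{lem}\label{Gradient}
If $u\in C^2(\overline B_R)$ is admissible and $\sigma_k(D^2u)\le\Lambda$, then
\[
|\nabla u(0)|\le C(n)\big(R^{-1}\osc_{B_R}u+\Lambda^{1/k}R\big).
\]
\end{lem}
\begin{proof}
Put $m=\osc_{B_R}u$, $b=4m/R^2$, $a=4nb+2\Lambda^{1/k}$ and $K=2aR+2m/R$. It suffices to show that
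\[
u(x)-u(y)-K|x-y|+a|x-y|^2-b|x|^2\le0\quad\text{on }\overline B_R\times\overline B_R,
\]
since we may then take $x=0$. Suppose there is a positive maximum at $(x,y)$. Then $0<|x-y|<R/2$ and $|x|<R/2$, so both points are interior.

Rotate so that $x-y$ is parallel to $e_n$, and put $X=D^2u(x)$, $Y=D^2u(y)$. Whenever $\xi-\eta$ is parallel to $e_n$, the second variation in the direction $(\xi,\eta)$ gives
\[
X\xi\cdot\xi-Y\eta\cdot\eta+2a|\xi-\eta|^2-2b|\xi|^2\le0.
\]
Choosing $(\xi,\eta)=(e_n,0)$, and then $\xi=\eta-\eta_ne_n$, we find
\[
X_{nn}\le-a,\qquad Y\ge(X'-2bI)\oplus(2a).
\]

Averaging $X$ with its reflection across $e_n^\perp$ shows that $X'\oplus X_{nn}\in\Gamma_k$. Hence the path $Z_s=(X'-\frac snI)\oplus(s-a)$, $0\le s\le a/2$, starts in $\Gamma_k$. Its last entry is negative. So, as long as it stays in $\Gamma_k$, we have $\sigma_{k-1}(Z_s)\le\sigma_{k-1}(Z_s')$, and
\[
\frac{d}{ds}\sigma_k(Z_s)\ge\sigma_k^{nn}-\frac1n\sum_i\sigma_k^{ii}
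=\sigma_{k-1}(Z_s')-\frac{n-k+1}{n}\sigma_{k-1}(Z_s)\ge0.
\]
Therefore $Z=Z_{a/2}\in\Gamma_k$.

The inequalities $\sigma_j(Z)>0$ read $\sigma_j(Z')>\frac a2\sigma_{j-1}(Z')$ for $j\le k$. They imply $\sigma_{k-1}(Z')\ge(a/2)^{k-1}$. Since $Y\ge Z+2a\,e_n\otimes e_n$, we reach the contradiction $\sigma_k(Y)\ge2a\,\sigma_{k-1}(Z')\ge4\Lambda$.
\end{proof}

\begin{lem}\label{Approx}
Let $\Omega$ be uniformly $(k-1)$-convex and let $u\in C(\overline\Omega)$ solve \eqref{Eq}, with $f$ as in \eqref{fBound}. Suppose $f_j,\varphi_j\in C^\infty(\overline\Omega)$ satisfy $1\le f_j\le\Lambda$, $f_j\to f$ in $L^1(\Omega)$, and $\varphi_j\to u$ uniformly on $\partial\Omega$. Then the smooth solutions $u_j$ with data $(f_j,\varphi_j)$ converge uniformly to $u$.
\end{lem}
\begin{proof}
Given $\tau>0$, choose a smooth $\phi$ with $|\phi-u|<\tau$ on $\partial\Omega$. For large $A$, the function $\phi+A\omega$ is a subsolution and $\phi-A\omega$ is superharmonic. Thus $|u_j-\phi|\le A|\omega|+2\tau$ for large $j$. Together with Lemma \ref{Gradient}, this makes the sequence equicontinuous on $\overline\Omega$. By weak continuity and comparison, every limit equals $u$.
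\end{proof}

\subsection{The Pogorelov computation}
The following lemma is the computation of Chou--Wang \cite{CW}, with the indices divided as in Sheng--Urbas--Wang \cite{SUW}. We prove it because we need the exact form of the terms that come from the right-hand side.

\begin{lem}\label{Pog}
Let $z\in C^4$ be admissible, let $v\in C^2$ satisfy $D^2v\in\overline\Gamma_k$, and assume $|\nabla z|,|\nabla v|\le K$. Put $\rho=v-z$, $\alpha=1/(4K^2)$ and $H=\log\sigma_k(D^2z)$. Suppose
\begin{equation}\label{G}
G=\rho_+^8\,e^{\alpha|\nabla z|^2/2}\,\lambda_{\max}(D^2z)
\end{equation}
has a positive interior local maximum. At that point let $\lambda_1=\lambda_{\max}(D^2z)$, with unit eigenvector $\xi$. Then
\[
\text{either}\quad\rho\lambda_1\le C(n)K^2\qquad\text{or}\quad \frac{H_{\xi\xi}}{\lambda_1}+\alpha\nabla z\cdot\nabla H\le-\frac{\alpha\lambda_1}{8n}.
\]
\end{lem}
\begin{proof}
Choose coordinates in which $\xi=e_1$ and $D^2z$ is diagonal at the point, with entries $\lambda_1\ge\dots\ge\lambda_n$. Write $F^i=F^{ii}(D^2z)$, $q_i=z_{11i}/\lambda_1$ and $S=\sum F^i\lambda_i^2$.

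The function $8\log\rho+\frac\alpha2|\nabla z|^2+\log z_{11}$ also has a local maximum there. Hence
\begin{equation}\label{First}
8\rho_i/\rho+\alpha z_i\lambda_i+q_i=0\quad\text{for each }i.
\end{equation}
By Lemma \ref{Garding}, $\sum F^i\rho_{ii}\ge-k$. The second derivative test therefore gives
\begin{equation}\label{Second}
0\ge-\frac{8k}\rho+\alpha S+\alpha\nabla z\cdot\nabla H+\frac1{\lambda_1}\sum F^iz_{11ii}-\sum F^i\Big(\frac{8\rho_i^2}{\rho^2}+q_i^2\Big).
\end{equation}

Let $\mathcal J=\{j:F^j>4F^1\text{ and }\lambda_j>-\lambda_1/5\}$. At a diagonal matrix, $D^2F[\eta,\eta]$ is the sum of a term involving only the diagonal of $\eta$ and of the terms $\frac{F^i-F^j}{\lambda_i-\lambda_j}\eta_{ij}^2$ with $i\ne j$. All of them are nonpositive by concavity. Differentiating $F(D^2z)=H$ twice, we get
\[
\sum F^iz_{11ii}\ge H_{11}+2\sum_{j\in\mathcal J}\frac{F^j-F^1}{\lambda_1-\lambda_j}z_{11j}^2\ge H_{11}+\frac54\lambda_1\sum_{j\in\mathcal J}F^jq_j^2.
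\]
By \eqref{First} and $2\alpha^2K^2=\alpha/2$,
\[
\frac{8\rho_i^2}{\rho^2}+q_i^2\le\frac\alpha2\lambda_i^2+
\begin{cases}\frac54q_i^2&\text{if }i\in\mathcal J,\\ CK^2/\rho^2&\text{if }i\notin\mathcal J.\end{cases}
\]
If $i\notin\mathcal J$, then $F^i\le4F^1$ or $\lambda_i^2\ge\lambda_1^2/25$. In both cases $F^i\le25S/\lambda_1^2$. Thus \eqref{Second} becomes
\[
0\ge\frac{H_{11}}{\lambda_1}+\alpha\nabla z\cdot\nabla H+\Big(\frac\alpha2-\frac{CK^2}{\rho^2\lambda_1^2}\Big)S-\frac{8k}\rho.
\]
By \eqref{Lower}, $S\ge F^1\lambda_1^2\ge\lambda_1/n$. If $\rho\lambda_1/K^2$ exceeds a large dimensional constant, then the bracket is at least $\alpha/4$ and $8k/\rho\le\alpha\lambda_1/(8n)$. This gives the second alternative.
\end{proof}

\section{Estimates for truncated solutions}
This section and the next share the following \textbf{hypotheses}:
\begin{enumerate}
\item $\Omega$ is uniformly $(k-1)$-convex;
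\item $u\in C^\infty(\overline\Omega)$ is admissible, and $f=\sigma_k(D^2u)$ satisfies \eqref{fBound};
\item $v\in C^\infty(\overline\Omega)$, $D^2v\in\overline\Gamma_k$, and $v\le u$ on $\partial\Omega$;
\item $u$, $v$ and $v-u$ are $L$-Lipschitz on $\overline\Omega$;
\item $f_0\in C^\infty(\overline\Omega)$ satisfies $\frac12\le f_0<f$.
\end{enumerate}
The function $f_0$ is needed only for the last assertion of Theorem \ref{Interior}. For everything else one may take $f_0\equiv\frac12$.

A constant is \emph{dimensional} if it depends only on $n$. It is \emph{structural} if it also depends on $\Lambda$, $L$, $\operatorname{diam}\Omega$ and $\|f_0\|_{C^2}$. Structural constants do not depend on derivatives of $f$. The letter $C$ denotes dimensional constants, and $t_0$ denotes a large structural constant.

Let $\psi=(v-u)_+$. Extended by zero, it is $L$-Lipschitz on $\R^n$. Set
\[
U=\{\psi>0\},\qquad g=\psi^8\Delta u,\qquad D_t=\{g>t\},\qquad J(t)=\int_{D_t}g.
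\]
We first truncate $u$ without regard to admissibility.

\begin{lem}\label{Obstacle}
For each $t\ge t_0$ there is $w\in C^\infty(\overline\Omega)$ such that $w-u$ has compact support in $U$,
\[
u\le w\le u+\psi/2,\qquad|\nabla w|\le CL,\qquad \psi^8D^2w\le CtI,
\]
and $|\{w>u\}|\le CJ(t)/t$.
\end{lem}
\begin{proof}
For $y\in U$ put $T=T(y)=t\psi(y)^{-8}$ and $r=r(y)=\psi(y)/(2L)$. On $\overline B_r(y)$ we have $\psi(y)/2\le\psi\le2\psi(y)$, so this ball lies in $U$. We take $t_0$ so large that $Tr\ge4L$ throughout $U$.

\textit{Step 1: Good points.}
Call $y\in U$ good if $\fint_{B_s(y)}|D^2u|\le2^{10}T$ for all $s\le r$. Let $\mathcal M$ be the centered Hardy--Littlewood maximal operator. By \eqref{Trace}, $y$ is good whenever $\mathcal Mg(y)\le3t$. Since $u$ is smooth, $y$ is also good whenever $\psi(y)$ is small enough. The function $\mathcal Mg$ is continuous, because $g$ is uniformly continuous. So the points that are not good lie in a compact subset of $U\cap\{\mathcal Mg>2t\}$. The weak $L^1$ inequality, applied to $g\chi_{D_t}$, gives
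\begin{equation}\label{Weak}
|\{\mathcal Mg>2t\}|\le CJ(t)/t.
\end{equation}

Let $y$ be good, and let $\tilde u$ be $u$ minus its tangent plane at $y$. If $s=|x-y|\le r/2$, subharmonicity and Taylor's formula give
\[
\tilde u(x)\le2^n\fint_{B_{2s}(y)}|\tilde u|\le Cs^2\int_0^1\fint_{B_{2\theta s}(y)}|D^2u|\,d\theta\le CTs^2.
\]
If $s\ge r/2$, then $\tilde u(x)\le2Ls\le Ts^2$. Hence $u$ is touched from above at $y$, on all of $\overline\Omega$, by a paraboloid $m+\frac a2|x-c|^2$ with $a=AT$, where $A\ge2$ is dimensional. Its vertex satisfies $|c-y|\le L/a\le r$. In particular $a\psi(c)^8\le2^8At$.

\textit{Step 2: An envelope of paraboloids.}
Let $\mathcal Q$ be the family of all paraboloids $Q=m+\frac a2|x-c|^2$ with
\[
a>0,\qquad a\psi(c)^8\le2^8At,\qquad Q\ge u\text{ on }\overline\Omega.
\]
Put $w_0=\inf_{\mathcal Q}Q$ in $U$, and $w_0=u$ elsewhere. Then $w_0\ge u$, with equality at good points. For every $y\in U$, the paraboloid $u(y)+\frac{L^2}{2T}+\frac T2|x-y|^2$ belongs to $\mathcal Q$. Therefore
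\[
w_0(y)\le u(y)+\frac{L^2}{2T}\le u(y)+\frac{\psi(y)}{16}.
\]

Now fix $y\in U$, and let $Q\in\mathcal Q$ satisfy $Q(y)\le u(y)+L^2/T$. We claim that $a\le2^{16}AT$. Otherwise $\psi(c)<\psi(y)/2$, so $|c-y|>r$. At the point $x$ of the segment $[y,c]$ with $|x-y|=r$ we would have
\[
Q(y)\ge Q(x)+\tfrac a2r^2\ge u(x)+4Lr\ge u(y)+3Lr.
\]
This contradicts $L^2/T\le Lr/4$, and the claim follows. Evaluating $Q\ge u$ at distance $L/T$ from $y$, in the direction $-\nabla Q(y)$, we then get $|\nabla Q(y)|\le CL$.

Passing to the limit along a minimizing sequence, we see that $w_0$ is touched from above at $y$ by a quadratic polynomial with slope at most $CL$ and Hessian at most $CT(y)I$. So $w_0$ is locally semiconcave in $U$, with $|\nabla w_0|\le CL$ and $D^2w_0\le Ct\psi^{-8}I$ in the sense of distributions.

\textit{Step 3: Smoothing.}
By Step 1, $w_0-u$ has compact support in $U\cap\{\mathcal Mg>2t\}$. Let $w=u+(w_0-u)*\phi_\delta$, where $\phi_\delta$ is a standard mollifier. Near that support, $\psi$ is continuous and positive, and $D^2u*\phi_\delta\to D^2u$ uniformly. Away from it, $w=w_0=u$. So for small $\delta$ all the stated bounds hold, the last one by \eqref{Weak}.
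\end{proof}

We now restore admissibility. It is essential that this costs only a dimensional factor in the Hessian bound.

\begin{prop}\label{Truncation}
There are a dimensional constant $C_0\ge2$ and a structural constant $K$ with the following property. For each $t\ge t_0$ there is $W\in C^{1,1}(\overline\Omega)$ such that, with $E=\{W>u\}$,
\begin{enumerate}
\item[(i)] $W\ge u$, $E\Subset U$ and $|\nabla W|\le K$;
\item[(ii)] $D^2W\in\overline\Gamma_k$ and $\sigma_k(D^2W)\ge f_0$ almost everywhere;
\item[(iii)] $\psi^8\Delta W\le C_0t$ almost everywhere;
\item[(iv)] $|E|\le C_0J(t)/t$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $w$ from Lemma \ref{Obstacle}. For $\beta>0$ let $z=z_\beta$ be the solution, given by Theorem \ref{CNS}, of
\[
\sigma_k(D^2z)=f_0+(f-f_0)e^{\beta(z-w)}\quad\text{in }\Omega,\qquad z=u\quad\text{on }\partial\Omega.
\]
Below, $\beta$ is large depending on all derivatives of $u$ and $w$. This dependence will disappear in the limit $\beta\to\infty$.

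We have $H=\log\sigma_k(D^2z)=\log(e^a+e^b)$, where
\[
a=\log f_0,\qquad b=\log(f-f_0)+\beta(z-w).
\]
Put $\gamma=e^b/(e^a+e^b)$. Since $\log(e^a+e^b)$ is convex in $(a,b)$,
\begin{equation}\label{Hder}
\nabla H=(1-\gamma)\nabla a+\gamma\nabla b,\qquad D^2H\ge(1-\gamma)D^2a+\gamma D^2b.
\end{equation}

\textit{Step 1: Bounds for $z$.}
Since $u\le w$, the function $u$ is a subsolution, so $z\ge u$. We claim that, for some $C_*$ independent of $\beta$,
\begin{equation}\label{Sandwich}
u\le z\le w+C_*|\omega|/\beta.
\end{equation}
At a positive maximum of $z-w+C_*\omega/\beta$ we would have $D^2w\in\Gamma_k$ and
\[
\sigma_k(D^2w)\ge\sigma_k(D^2z)>f_0+(f-f_0)e^{C_*|\omega|}.
\]
Outside the support of $w-u$ this is impossible, since $\sigma_k(D^2w)=f$ there. On that support $|\omega|$ has a positive lower bound, so it is impossible once $C_*$ is large.

\textit{Step 2: The gradient.}
We have $w=u$ near $\partial\Omega$. So \eqref{Sandwich} gives $|\nabla z|\le L+1$ on $\partial\Omega$ for large $\beta$.

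Translate so that $0\in\Omega$. Let $e$ be a unit vector and $A_1=(2\Lambda)^{1/k}(1+\|\nabla a\|_\infty)$. At an interior maximum of $z_e+\frac{A_1}2|x|^2$,
\[
0\ge H_e+A_1\sum F^{ii}(D^2z).
\]
Suppose that $z_e\ge w_e+1$ at this point. Then $b_e\ge\beta/2$ for large $\beta$, so $H_e\ge-\|\nabla a\|_\infty+\gamma\beta/2$. If $\gamma\ge\frac12$, this is positive for large $\beta$, a contradiction. If $\gamma<\frac12$, then $\sigma_k(D^2z)\le2f_0\le2\Lambda$, and \eqref{Lower} gives a contradiction.

Hence $|\nabla z|\le K$ for a structural $K$. We enlarge $K$ so that it also bounds $|\nabla w|$ and $|\nabla v|$.

\textit{Step 3: The Hessian.}
The function $G$ in \eqref{G} vanishes on $\partial\Omega$. Suppose it has a positive maximum, and use the notation of Lemma \ref{Pog} at that point. Note that $0<\rho\le\psi$ there. We claim that
\begin{equation}\label{Claim}
\rho^8\lambda_1\le Ct.
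\end{equation}
If $\lambda_1\le2w_{\xi\xi}$, this follows from Lemma \ref{Obstacle}. If $\lambda_1\le1$ or $\rho\lambda_1\le CK^2$, it follows from $t\ge t_0$.

In the remaining case we use $\alpha\nabla z\cdot(\nabla z-\nabla w)\ge-\alpha K^2=-\frac14$. For large $\beta$ it gives
\[
\frac{b_{\xi\xi}}{\lambda_1}+\alpha\nabla z\cdot\nabla b\ge\beta\Big(\frac12-\frac14\Big)-(1+\alpha K)\,C\|\log(f-f_0)\|_{C^2}\ge0.
\]
The same expression with $a$ in place of $b$ is bounded below by a structural constant. By \eqref{Hder} and the second alternative of Lemma \ref{Pog}, $\lambda_1$ is bounded by a structural constant. So \eqref{Claim} holds again, because $t\ge t_0$.

Since $1\le e^{\alpha|\nabla z|^2/2}\le2$, we conclude that
\begin{equation}\label{zHess}
(v-z)_+^8\,\Delta z\le Ct\quad\text{in }\Omega.
\end{equation}

\textit{Step 4: The limit.}
Along a subsequence, $z_\beta\to W$ uniformly. By \eqref{Sandwich}, $u\le W\le w$. This gives (i) and (iv), and also $v-W\ge\psi/2$ in $U$.

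By \eqref{zHess} and \eqref{Trace}, $D^2z_\beta$ is bounded on compact subsets of $U$ as $\beta\to\infty$, and it converges weakly-$*$ to $D^2W$ there. So (iii) holds in $U$. Property (ii) holds in $U$ because $\overline\Gamma_k$ is convex and $\sigma_k^{1/k}$ is concave. Outside a compact subset of $U$ we have $W=u$, which completes the proof.
\end{proof}

\section{Estimates on level sets of the solution}
Comparing $u$ with its truncation gives two decay estimates for $J$.

\begin{lem}\label{Decay}
Let $\eta=1/(4k\Lambda C_0)$. For $t\ge t_0$,
\begin{equation}\label{Decay1}
J(C_0t)\le\tfrac12J(t)+C_0t\,|D_{\eta t}|.
\end{equation}
If in addition $f\le e^\delta f_0$, then for a structural constant $C_1$,
\begin{equation}\label{Decay2}
J(2C_0t)\le2C_0\big(C_1/t+C_0\sqrt{2\delta\Lambda}\,\big)J(t).
\end{equation}
\end{lem}
\begin{proof}
Let $W$ and $E$ be as in Proposition \ref{Truncation}. Put $h=W-u$ and $g_W=\psi^8\Delta W$.

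\textit{Step 1: Two integrations by parts.}
The function $h$ is $C^{1,1}$, nonnegative and compactly supported in $U$. Both $\nabla h$ and $D^2h$ vanish almost everywhere outside $E$. In particular, by (iii),
\begin{equation}\label{Incl}
D_{C_0t}\subset E\quad\text{up to a null set.}
\end{equation}
For a structural $C_1$ we also have
\begin{equation}\label{IBP1}
\int_E(g-g_W)=-\int_\Omega\psi^8\Delta h=\int_E\nabla(\psi^8)\cdot\nabla h\le C_1|E|.
\end{equation}

Let $\mu_1\le\dots\le\mu_k$ be the numbers of Lemma \ref{Garding} for $M=D^2u$ and $N=D^2W$. Then
\begin{equation}\label{gW}
g_W\le\min\{C_0t,\ \mu_kg\}.
\end{equation}
By \eqref{Div}, $\int_\Omega\sigma_k^{ij}(D^2u)h_{ij}=0$. In terms of the $\mu_i$, this says
\begin{equation}\label{IBP2}
\int_Ef\sum\mu_i=k\int_Ef.
\end{equation}

\textit{Step 2: Proof of \eqref{Decay1}.}
From \eqref{IBP2} and \eqref{fBound} we get $\int_E\mu_k\le k\Lambda|E|$. We use the second bound in \eqref{gW} on $E\setminus D_{\eta t}$, and the first on $D_{\eta t}$. With \eqref{Incl} and \eqref{IBP1}, this gives
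\[
J(C_0t)\le\int_Eg_W+C_1|E|\le(\eta tk\Lambda+C_1)|E|+C_0t|D_{\eta t}|.
\]
By (iv), the first term on the right is at most $(\frac14+C_0C_1/t)J(t)$. It suffices to take $t_0\ge4C_0C_1$.

\textit{Step 3: Proof of \eqref{Decay2}.}
By (ii), $\prod\mu_i\ge f_0/f\ge e^{-\delta}$. So \eqref{IBP2} yields
\[
\int_Ef\sum(\mu_i-1-\log\mu_i)\le\delta\Lambda|E|,
\]
and every term of the sum is nonnegative. We have $(1-1/\mu)_+^2\le2(\mu-1-\log\mu)$ for $\mu>0$. By \eqref{gW} and the Cauchy--Schwarz inequality,
\[
\int_E(g_W-g)_+\le C_0t\int_E(1-1/\mu_k)_+\le C_0t\sqrt{2\delta\Lambda}\,|E|.
\]
On $D_{2C_0t}$ we have $g-g_W\ge g/2$. Using \eqref{Incl} and \eqref{IBP1},
\[
\tfrac12J(2C_0t)\le\int_E(g-g_W)_+\le\big(C_1+C_0t\sqrt{2\delta\Lambda}\,\big)|E|.
\]
Now apply (iv).
\end{proof}

\begin{prop}\label{Weighted}
There is a dimensional $c\in(0,1)$ such that, with $\eps_0=c/\Lambda$,
\[
\int_\Omega\big((v-u)_+^8\,|D^2u|\big)^{1+\eps_0}
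\]
is bounded by a structural constant. Moreover, for each $p\in(1,\infty)$ there is $\delta=\delta(n,p,\Lambda)\in(0,\frac12)$ such that, if $f\le e^\delta f_0$, the same holds with exponent $p$. The bound then also depends on $p$.
\end{prop}
\begin{proof}
By \eqref{Trace} it suffices to estimate $g$. Note that $\|g\|_{L^1}=-\int\nabla(\psi^8)\cdot\nabla u$ is bounded by a structural constant.

For $s\in(0,1)$ let $X=\int g^{1+s}$, which is finite because $u$ is smooth. By Fubini's theorem,
\[
s\int_0^\infty t^{s-1}J(t)\,dt=X,\qquad(1+s)\int_0^\infty t^s|D_t|\,dt=X.
\]
We multiply \eqref{Decay1} by $st^{s-1}$ and integrate over $(t_0,\infty)$. On $(0,t_0)$ we use $J\le\|g\|_{L^1}$ instead. The result is
\[
C_0^{-s}X\le t_0^s\|g\|_{L^1}+\big(\tfrac12+sC_0\eta^{-1-s}\big)X.
\]
Take $s=c'\eta$, with $c'$ small and dimensional. Then $\eta^{-s}\le2$, $C_0^{-s}\ge\frac34$ and $sC_0\eta^{-1-s}\le\frac18$. Hence $X\le8t_0^s\|g\|_{L^1}$, which proves the first assertion.

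For the second, choose $\delta$ so small, and then $t$ so large, that \eqref{Decay2} reads $J(2C_0t)\le(2C_0)^{-p}J(t)$. Iteration shows that $t^pJ(t)$ is bounded. We conclude from the identity $\int g^p=(p-1)\int_0^\infty t^{p-2}J(t)\,dt$.
\end{proof}

\section{Estimates near the boundary}
The weight in Proposition \ref{Weighted} vanishes on $\partial\Omega$. To remove it, we show that a thin boundary layer carries little of the mass of $\Delta u$.

Let $\Omega$ and $\varphi$ be as in Theorem \ref{Global}. In this section, constants depend on $n$, $\Lambda$, $\Omega$ and $\varphi$. Let $v$ be the smooth solution of $\sigma_k(D^2v)=\frac12$ with $v=\varphi$ on $\partial\Omega$. Let $\mathcal S$ be the class of admissible $z\in C^\infty(\overline\Omega)$ with $1\le\sigma_k(D^2z)\le\Lambda$ and $z=\varphi$ on $\partial\Omega$. We write $\Omega_r=\{x\in\Omega:\omega(x)>-r\}$, so that $|\Omega_r|\le Cr$, and we let $\nu$ be the outer unit normal.

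\begin{lem}\label{Barriers}
There are constants $A,c,C>0$ such that $\varphi+A\omega$ is admissible and every $z\in\mathcal S$ satisfies
\begin{equation}\label{Bar}
\varphi+A\omega\le z\le v+c\omega,\qquad|\nabla z|\le C.
\end{equation}
If $z$ is a convex combination of elements of $\mathcal S$, then on $\partial\Omega$ the restriction $M'$ of $D^2z$ to the tangent plane satisfies $|M'|\le C$ and $\sigma_{k-1}(M')\ge c$.
\end{lem}
\begin{proof}
For large $A$ and small $c$ we have $\sigma_k(D^2(\varphi+A\omega))\ge\Lambda$ and $\sigma_k(D^2(v+c\omega))\le1$. Comparison gives the bounds on $z$. Then $|z-\varphi|\le C\operatorname{dist}(\cdot,\partial\Omega)$, and the gradient bound follows from Lemma \ref{Gradient} applied in maximal interior balls.

For a convex combination $z$, write $z-v=\theta\omega$, where $\theta$ is smooth and $c\le\theta\le C$. On $\partial\Omega$ we have $M'=(D^2v)'+\theta(D^2\omega)'$. Both terms lie in $\Gamma_{k-1}$, so $\sigma_{k-1}(M')\ge\sigma_{k-1}((D^2v)')$, which has a positive lower bound.
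\end{proof}

\begin{prop}\label{Layer}
If $u\in\mathcal S$, then $\int_{\Omega_s}\Delta u\le Cs^{1/3}$ for all $s>0$.
\end{prop}
\begin{proof}
Since $\int_\Omega\Delta u\le C$, we may assume that $s$ is small. Put $r=s^{1/3}$ and $f=\sigma_k(D^2u)$. Choose a smooth $\bar f$ with $1\le\bar f\le f$, such that $\bar f=1$ in $\Omega_r$ and $\bar f=f$ outside $\Omega_{2r}$. Let $z\in\mathcal S$ solve $\sigma_k(D^2z)=\bar f$. Then $h=z-u\ge0$, and $h=0$ on $\partial\Omega$.

\textit{Step 1: The normal derivatives are close.}
Put $a^{ij}=\int_0^1\sigma_k^{ij}(D^2u+\theta D^2h)\,d\theta$. By \eqref{Div}, $\bar f-f=\partial_i(a^{ij}h_j)$. On $\partial\Omega$ we have $h_\nu\le0$, and $a^{ij}\nu_i\nu_j\ge c$ by Lemma \ref{Barriers}. The divergence theorem gives
\begin{equation}\label{Flux}
\int_{\partial\Omega}|h_\nu|\le C\int_\Omega(f-\bar f)\le Cr.
\end{equation}

\textit{Step 2: The Hessian of $z$ on $\partial\Omega$.}
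We follow \cite{CNS}, keeping track of $r$. Near a boundary point, taken as the origin, write $\partial\Omega$ as $x_n=\frac12\sum_{j<n}\kappa_jx_j^2+O(|x'|^3)$. For $i<n$ let
\[
T=\partial_i+\kappa_i(x_i\partial_n-x_n\partial_i),\qquad\mathcal L=F^{lm}(D^2z)\partial_{lm}.
\]
The field $T$ generates rigid motions, so $\mathcal L(Tz)=0$ in $\Omega_r$. Hence $\zeta=T(z-\varphi)$ satisfies
\[
|\mathcal L\zeta|\le C\sum F^{ll}\quad\text{and}\quad|\zeta|\le C\quad\text{in }\Omega_r.
\]
On $\partial\Omega$ we have $T\omega=O(|x|^2)$, and $\nabla(z-\varphi)$ is a bounded multiple of $\nabla\omega$. So $|\zeta|\le C|x|^2$ there.

For small $c$ the matrix $D^2\omega-3cI$ lies in $\Gamma_k$, and therefore $\mathcal L(\omega-c|x|^2)\ge c\sum F^{ll}$. The maximum principle in $\Omega_r$ now gives
\[
|\zeta|\le\frac Cr\big(c|x|^2-\omega\big).
\]
Differentiating at the origin, we get $|z_{in}(0)|\le C/r$.

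Expanding the principal minors at the origin, we find $1=z_{nn}\,\sigma_{k-1}(M')+O(r^{-2})$. By Lemma \ref{Barriers} and \eqref{Trace}, it follows that $|D^2z|\le Cr^{-2}$ on $\partial\Omega$.

\textit{Step 3: The Hessian of $z$ near $\partial\Omega$.}
We use Lemma \ref{Pog} with the admissible function $\varphi+(A+1)\omega+r$ in place of $v$. By \eqref{Bar}, the corresponding $\rho$ satisfies
\[
r-C|\omega|\le\rho\le r-|\omega|.
\]
So $\{\rho>0\}\cap\Omega\subset\Omega_r$, where $H\equiv0$. At a positive interior maximum of $G$ only the first alternative can hold, and it gives $G\le Cr^7$. On $\partial\Omega$, Step 2 gives $G\le Cr^6$. Thus $\Delta z\le Cr^{-2}$ in $\Omega_{cr}$, and in particular in $\Omega_{2s}$.

\textit{Step 4: Returning to $u$.}
The function $\chi=(1+\omega/(2s))_+^2$ is subharmonic. It equals $1$ on $\partial\Omega$, vanishes outside $\overline\Omega_{2s}$, and is at least $\frac14$ in $\Omega_s$. By Green's formula, Step 3 and \eqref{Flux},
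\[
\frac14\int_{\Omega_s}\Delta u\le\int_\Omega\chi\Delta z-\int_\Omega h\Delta\chi-\int_{\partial\Omega}h_\nu\le C\frac{s}{r^2}+Cr\le Cs^{1/3}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{Global} and \ref{Interior}}
We take $\eps=\eps_0/50$, with $\eps_0$ from Proposition \ref{Weighted}.

\begin{proof}[Proof of Theorem \ref{Global}]
By Lemma \ref{Approx} with $\varphi_j=\varphi$, and by weak compactness in $W^{2,1+\eps}$, it suffices to prove the estimate for $u\in\mathcal S$.

Apply Proposition \ref{Weighted} with $f_0\equiv\frac12$ and with the function $v$ of Section 5. By \eqref{Bar}, the Lipschitz constants are under control and $v-u\ge c|\omega|$. On $A_j=\Omega_{2^{-j}}\setminus\Omega_{2^{-j-1}}$, $j\ge0$, Propositions \ref{Weighted} and \ref{Layer} give
\[
\int_{A_j}|D^2u|^{1+\eps_0}\le C2^{16j},\qquad\int_{A_j}|D^2u|\le C2^{-j/3}.
\]
By H\"older's inequality,
\[
\int_{A_j}|D^2u|^{1+\eps}\le C\,(2^{16j})^{1/50}(2^{-j/3})^{49/50}=C2^{-j/150}.
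\]
These bounds are summable in $j$. The set $\Omega\setminus\Omega_1$ is covered by Proposition \ref{Weighted} alone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Interior}]
Fix $\tau>0$. For small $\kappa>0$, the domain $\Omega'=\{\omega<-\kappa\}$ is uniformly $(k-1)$-convex, and $v\le u+\tau$ on $\overline\Omega\setminus\Omega'$. Choose a mollification $v_1$ of $v$ with $|v_1-v|\le\tau$ on $\overline{\Omega'}$, and put $\tilde v=v_1-3\tau$.

Let $u_j$ be as in Lemma \ref{Approx}. By Lemma \ref{Gradient}, these functions are uniformly Lipschitz on $\overline{\Omega'}$. For large $j$,
\[
\tilde v\le u_j\quad\text{on }\partial\Omega',\qquad\tilde v-u_j\ge\tau\quad\text{on }\{v-u\ge6\tau\}.
\]
Proposition \ref{Weighted} in $\Omega'$, with $f_0\equiv\frac12$, bounds $D^2u_j$ in $L^{1+\eps_0}(\{v-u>6\tau\})$ uniformly in $j$. Since $\tau$ is arbitrary, the first assertion follows.

If $f$ is continuous, we choose $f_j\to f$ locally uniformly. Given $p$, take $\delta$ from Proposition \ref{Weighted}, and fix a smooth $f_0$ with $e^{-\delta}f<f_0<f$ on $\overline{\Omega'}$. The same inequalities hold for $f_j$ when $j$ is large. The second part of Proposition \ref{Weighted} then gives a uniform bound in $L^p$.
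\end{proof}

\section{Proof of Theorem \ref{Quadratic}}
For $k=2$, the function $v$ in Theorem \ref{Interior} can always be constructed. The barrier in the next lemma is modelled on the test functions of Guan--Qiu \cite{GQ} and Shankar--Yuan \cite{ShY}. We recall a separation argument of this kind from recent work on interior Hessian estimates for $\sigma_2=1$ in all dimensions, which we believe is due to Z.~Li and K.~Wu. We claim no credit for the lemma, and include a proof for completeness.

\begin{lem}\label{Separation}
Let $k=2$. Let $u\in C^\infty(\overline B_1)$ be admissible and $L$-Lipschitz, with $\sigma_2(D^2u)\ge1$. Let $v$ be the admissible solution of $\sigma_2(D^2v)=\frac12$ with $v=u$ on $\partial B_1$. Then $v-u\ge c_*(n,L)>0$ in $B_{1/8}$.
\end{lem}
\begin{proof}
We have $u\le v\le\max u$. By Lemma \ref{Gradient}, after enlarging $L$ we may assume that $L\ge1$ and $|\nabla v|\le L$ in $B_{3/4}$. Put $\psi=v-u\ge0$.

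\textit{Step 1: Separation on a small ball.}
Let $a^{ij}=\sigma_2^{ij}(\frac12D^2(u+v))$. Then $-a^{ij}\psi_{ij}\ge\frac12$. We test this with a cutoff function supported in $B_{1/8}$ and use \eqref{Div}. This gives
\[
1\le C\sup_{B_{1/8}}\psi\int_{B_{1/8}}\Delta(u+v)\le CL\sup_{B_{1/8}}\psi.
\]
So there is $y\in B_{1/8}$ with $\psi\ge c_1$ on $\overline B_r(y)$, where $c_1>0$ and $r\in(0,\frac18)$ depend only on $n$ and $L$.

\textit{Step 2: A barrier.}
Let $\mathcal L=\sigma_2^{ij}(D^2v)\partial_{ij}$. Then $\mathcal Lv=1$. By Lemma \ref{Garding} and the arithmetic-geometric mean inequality, $\mathcal Lu\ge\sqrt2$. Hence $\mathcal L\psi\le0$.

Put $b=r/(2\sqrt nL)$ and $a=9n/b$, so that $a\ge128L$. Define
\[
\phi=(x-y)\cdot\nabla v-v+v(y)+\frac a2|x-y|^2-\frac b2|\nabla v|^2.
\]
We claim that $\mathcal L(e^{-N\phi})\ge0$ in $B_{1/2}(y)\setminus B_r(y)$, where $N=64n^2a/r^2$.

At a given point, diagonalize $D^2v$ and write $S^i=\sigma_2^{ii}=\Delta v-\lambda_i$. Note that $\Delta v\ge1$. For each $i$,
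\begin{equation}\label{Si}
S^i(1+\lambda_i^2)\ge\Delta v/8.
\end{equation}
This is clear if $\lambda_i\le\Delta v/2$. Otherwise it follows from $S^i\ge1/(2\Delta v)$, which is \eqref{Lower}.

Now fix $i$ with $|x_i-y_i|\ge r/\sqrt n$. Since $\mathcal L(\nabla v)=0$,
\[
\mathcal L\phi=1+(n-1)a\Delta v-b\sum_lS^l\lambda_l^2\le na\Delta v-bS^i\lambda_i^2.
\]
If $\lambda_i\le-a/3$, then $S^i\ge\Delta v$, so $\mathcal L\phi\le0$ and the claim holds at this point.

Suppose instead that $\lambda_i>-a/3$. Since $b|v_i|\le|x_i-y_i|/2$, we can write $\phi_i=(x_i-y_i)(a+\theta\lambda_i)$ with $\theta\in[\frac12,\frac32]$. In this range $(a+\theta\lambda_i)^2\ge(1+\lambda_i^2)/8$. By \eqref{Si},
\[
NS^i\phi_i^2\ge\frac{Nr^2}{64n}\Delta v=na\Delta v\ge\mathcal L\phi,
\]
and the claim holds again.

\textit{Step 3: Propagation.}
In $\overline B_{1/2}(y)$ we have $|\phi-\frac a2|x-y|^2|\le2L\le a/64$. So $\phi\ge7a/64$ on $\partial B_{1/2}(y)$, and $\phi\le3a/64$ in $B_{1/4}(y)$. The maximum principle gives
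\[
\psi\ge c_1e^{-2NL}\big(e^{-N\phi}-e^{-7Na/64}\big)\quad\text{in }B_{1/2}(y)\setminus B_r(y).
\]
Together with Step 1, this bounds $\psi$ from below in $B_{1/4}(y)\supset B_{1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Quadratic}]
We apply Lemma \ref{Approx} in $B_{7/8}$ and use Lemma \ref{Gradient}. We then rescale balls of radius $\frac14$ centered in $B_{1/2}$ to unit size. By a covering argument, it suffices to bound $\int_{B_{1/8}}|D^2u|^{1+\eps}$ in terms of $n$, $\Lambda$ and $L$, for $u$ as in Lemma \ref{Separation} with $\sigma_2(D^2u)\le\Lambda$.

Let $v$ and $c_*$ be as in that lemma. For $x_0\in\partial B_1$, the concave function $u(x_0)+L\sqrt{2(1-x\cdot x_0)}$ dominates $v$ on $\partial B_1$. Since $v$ is subharmonic, it dominates $v$ in $B_1$. Taking $x_0=x/|x|$, we obtain
\[
v(x)-u(x)\le3L\sqrt{1-|x|}.
\]
So $v-c_*/2\le u$ on $\partial B_R$ for some $R=R(n,L)\in(\frac12,1)$. By Lemma \ref{Gradient}, the gradient of $v$ in $B_R$ is bounded in terms of $n$ and $L$.

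We now apply Proposition \ref{Weighted} in $B_R$, with $v-c_*/2$ in place of $v$ and with $f_0\equiv\frac12$. The weight is at least $(c_*/2)^8$ in $B_{1/8}$, and the theorem follows.
\end{proof}

\end{document}
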